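\documentclass[11pt,letterpaper]{article}

\usepackage{amsmath,amsthm,amsfonts}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Online metric allocation via a perturbed leader}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the metric allocation problem, an online algorithm spreads one unit of a resource over an $n$-point metric space. It pays for transporting the resource, and in every step each point charges a convex non-increasing function of the amount it holds. Bansal and Coester proved that weighted stars admit an $O(\log n)$-competitive algorithm, and even one with $(1+\epsilon)$-competitive service cost and $O(1/\epsilon+\log n)$-competitive movement cost.

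\smallskip

We give a short proof of a stronger statement: the service cost can be $1$-competitive while the movement cost is $O(\log n)$-competitive. The algorithm, a reweighted form of Sellke's functional Steiner point, adds a random linear reward to the offline problem and moves to the expected endpoint of the optimum. The analysis rests on one exchange argument and one integration by parts.

\smallskip

The same proof works on trees and gives an $O(\log^3 n)$-competitive algorithm on every metric, answering a question of Bansal and Coester.
\end{abstract}

\section{Introduction}

The \emph{metric allocation problem} (MAP) of Bansal and Coester~\cite{BC21} is played on a metric space $(M,d)$ with $n$ points. An allocation is a vector in $\Delta=\{x\in\R_+^M\colon\sum_i x_i=1\}$, and an initial allocation $x(0)$ is given. In step $t=1,2,\dots$, every point $i$ reveals a convex non-increasing function $c_{t,i}\colon[0,1]\to\R_+$, and the algorithm then picks $x(t)\in\Delta$. Its \emph{service cost} is $c_t(x(t)):=\sum_i c_{t,i}(x_i(t))$. Its \emph{movement cost} is the least cost of transporting $x(t-1)$ to $x(t)$ under $d$.

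MAP contains randomized metrical task systems (MTS) and the fractional $k$-server problem on the same space, and is itself a case of convex function chasing~\cite{BC21}. Our main subject is the \emph{weighted star}, where $d(i,j)=w_i+w_j$ for $i\ne j$ and some weights $w_i>0$.

\subsection{Understanding weighted stars}

Logarithmic bounds for MTS and paging on stars are usually obtained by multiplicative updates, in which $x_i$ moves at a rate governed by its distance from a fixed value such as $0$ or $1/k$. MAP offers no such value, because its cost functions can bend anywhere and at any scale. Bansal and Coester therefore maintain a moving baseline that estimates the right value. They run continuous-time mirror descent with a regularizer that follows the baseline, and control a modified Bregman divergence by a case analysis. Theirs is the only earlier proof that we know of.

We avoid the question of scale by working with prices instead of amounts. Whatever the cost functions are, moving the resource into or out of $i$ costs $w_i$ per unit. So $[0,w_i]$ is a natural range for a price at $i$, and nothing has to be estimated.

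\subsection{Results and techniques}

Let $\OPT$ be the optimal total (service plus movement) offline cost. A cost of the algorithm is \emph{$\alpha$-competitive} if it is at most $\alpha\cdot\OPT$ plus a constant that depends only on the metric.

\begin{theorem}\label{thm:star}
MAP on weighted stars has a deterministic algorithm whose service cost is $1$-competitive and whose movement cost is $(2e\ln n+2)$-competitive. In particular, its total cost is $O(\log n)$-competitive.
\end{theorem}

This contains the main theorem of~\cite{BC21} in both its forms: the $O(\log n)$ bound (their Theorem~1), and the refinement with ratios $1+\epsilon$ for service and $O(1/\epsilon+\log n)$ for movement (their Theorem~2). It also removes the dependence on $\epsilon$. The order $\log n$ is optimal already for MTS~\cite{BLS92}.

\paragraph{A perturbed leader.}
We draw random prices once, reward an offline solution for the value of its final allocation, and follow the expected final allocation of the best solution. The closest earlier work is Sellke's \emph{functional Steiner point}~\cite{Sel20}, which builds on~\cite{BKLLS20} (see also~\cite{AGGT21}). It is this rule with prices uniform in the dual unit ball. For arbitrary convex costs, its service ratio is $1$ and its movement ratio is the dimension. Our service cost analysis is a discrete-time version of Sellke's, and the plan of integrating by parts and then telescoping also comes from there.

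\paragraph{From $n$ to $\log n$.}
We add two ingredients. First, a new cost at a point $r$ draws the resource only towards $r$, so the movement is a single partial derivative. This is an instance of the classical theory of substitutes in network flows~\cite{GP81,GV85}, and we include the short proof. Second, we give the prices a density proportional to $a^{\ln n}$, which bounds the expectations of all $n$ partial derivatives by one common expression.

\paragraph{Arbitrary metric spaces.}
Bansal and Coester ask whether MAP has a polylogarithmic competitive ratio on all metrics. Our proof carries over to trees, which answers this question.

\begin{theorem}\label{thm:general}
MAP on any $n$-point metric has a deterministic algorithm whose service cost is $1$-competitive and whose movement cost is $O(\log^3 n)$-competitive.
\end{theorem}

\subsection{Other related work}

Following a perturbed leader is a standard method in online learning~\cite{KV05}, where it has also been analyzed by smoothing and integration by parts~\cite{ALST14}. Our exchange argument is a relative of the quasiconvexity of $k$-server work functions~\cite{KP95}.

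For MTS on weighted stars, the guarantees of Theorem~\ref{thm:star} were obtained, up to the constant, by mirror descent~\cite{BCLL19}. Kesselheim, Molinaro, Patton and Singla~\cite{KMPS26} recently derived logarithmic ratios for MTS on stars and for weighted paging from the minimax theorem, by tracking the posterior of the offline optimum. Posteriors also underlie the recent $O(\log^2k)$ bound for randomized $k$-server~\cite{OAI26}. The allocation problems solved there and in~\cite{BBMN15} concern $k$ discrete servers, and their bounds grow with $k$.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:star} proves Theorem~\ref{thm:star} and relies on none of the works above. Section~\ref{sec:general} proves Theorem~\ref{thm:general}, and Section~\ref{sec:conclusion} states two open questions.

\section{Preliminaries}\label{sec:prelim}

Let $M=\{1,\dots,n\}$ be a weighted star with $n\ge2$, let $D:=\max_i w_i$, and let $T$ be the number of steps. We write $[a]_+:=\max\{a,0\}$ and
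\[
\norm{z}:=\sum_i w_i|z_i|,\qquad \norm{z}_+:=\sum_i w_i[z_i]_+ .
\]
Both satisfy the triangle inequality, and moving from $x$ to $x'$ costs $\norm{x'-x}$. A \emph{trajectory} of length $t$ is a sequence $y=(y(0),\dots,y(t))$ in $\Delta$ with $y(0)=x(0)$. Its cost up to step $t$ is
\[
C_t(y):=\sum_{s=1}^t\Big(\norm{y(s)-y(s-1)}+c_s(y(s))\Big),
\]
so $\OPT=\min_y C_T(y)$. As $|a|=2[a]_+-a$ and the linear terms telescope, every trajectory of length $T$ satisfies
\begin{equation}\label{eq:onesided}
\sum_{t=1}^T\norm{y(t)-y(t-1)}\le 2\sum_{t=1}^T\norm{y(t)-y(t-1)}_++D .
\end{equation}
We assume that the $c_{t,i}$ are continuous, so that all our minima are attained.\footnote{This loses no generality. A convex non-increasing function on $[0,1]$ can jump only at $0$. Replace its value there by its limit, which does not increase $\OPT$, and play $(1-\epsilon_t)x(t)+\epsilon_t(\frac1n,\dots,\frac1n)$ instead of $x(t)$. The original and modified costs agree at this point. A small enough $\epsilon_t>0$ adds at most $2^{-t}$ to the total modified cost.}

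\section{An algorithm for weighted stars}\label{sec:star}

\subsection{Algorithm}

Let $\eta:=\ln n$, and let $u_1,\dots,u_n\in[0,1]$ be independent with density $f(a):=(\eta+1)a^\eta$. The \emph{reward} of an allocation $z$ is $R_u(z):=\sum_i u_iw_iz_i\in[0,D]$. Define
\begin{equation}\label{eq:F}
F_t(u):=\min_y\ \big\{C_t(y)-R_u(y(t))\big\},
\end{equation}
where $y$ ranges over trajectories of length $t$. The \emph{leader} $z(t)$ is the endpoint $y(t)$ of a minimizer. It depends only on $u$ and on $c_1,\dots,c_t$, and we will see that it is unique for almost every $u$. In step $t$, the algorithm moves to
\[
x(t):=\E[z(t)].
\]

\subsection{Basic properties}

For the analysis, we add the $n$ costs of step $t$ one at a time. For $t\ge1$ and $0\le r\le n$, let
\[
H_{t,r}(y):=C_{t-1}(y)+\norm{y(t)-y(t-1)}+\sum_{i\le r}c_{t,i}(y_i(t))-R_u(y(t)),
\]
and let $F_{t,r}(u)$ be the minimum of $H_{t,r}$ over trajectories of length $t$.

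\begin{lemma}\label{lem:basic}
On the cube $[0,1]^n$,
\begin{enumerate}
\item[(a)] $F_{t-1}=F_{t,0}\le F_{t,1}\le\dots\le F_{t,n}=F_t$;
\item[(b)] $F_T-F_0\le\OPT+D$;
\item[(c)] $F_{t,r}$ is Lipschitz. For almost every $u$, all minimizers of $H_{t,r}$ have the same endpoint $z(t,r)$, and $\partial_iF_{t,r}(u)=-w_iz_i(t,r)$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $R_u(y(t))-R_u(y(t-1))\le\norm{y(t)-y(t-1)}$. So in minimizing $H_{t,0}$ we may take $y(t)=y(t-1)$, which gives $F_{t,0}=F_{t-1}$. The inequalities hold because costs are non-negative, and $F_{t,n}=F_t$ by definition.

(b) Rewards lie in $[0,D]$, so $F_T\le\OPT$ and $F_0\ge-D$.

(c) For fixed $y$, the value $H_{t,r}(y)$ is affine in $u$, with bounded gradient $(-w_iy_i(t))_i$. Hence $F_{t,r}$ is concave and Lipschitz, and thus differentiable almost everywhere. At an interior point of differentiability, the affine function of any minimizer touches $F_{t,r}$ from above, so the two have the same gradient.
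\end{proof}

From now on we discard the null set of exceptional $u$. By (a) and (c), $z(t,0)=z(t-1)$ and $z(t,n)=z(t)$.

\subsection{Service cost analysis}

\begin{lemma}\label{lem:service}
$\sum_{t=1}^T c_t(z(t))\le\OPT+D$.
\end{lemma}

\begin{proof}
If $y$ attains the minimum in~\eqref{eq:F}, then by Lemma~\ref{lem:basic}(a),
\[
F_t(u)=H_{t,0}(y)+c_t(z(t))\ge F_{t-1}(u)+c_t(z(t)).
\]
Sum over $t$ and apply Lemma~\ref{lem:basic}(b).
\end{proof}

\subsection{Movement cost analysis}

We first show that when a cost is added at $r$, no other point gains resource.

\begin{lemma}\label{lem:exchange}
For $1\le r\le n$ and $j\ne r$, we have $z_j(t,r)\le z_j(t,r-1)$.
\end{lemma}

\begin{proof}
We view a trajectory $y$ as a flow. Take a source, a sink, and one copy of the star (a center and $n$ leaves) for each step $s=1,\dots,t$. Write $(i,s)$ for leaf $i$ of copy $s$. For every $i$, read $(i,0)$ as the source and $(i,t+1)$ as the sink. There are two kinds of arcs.
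\begin{itemize}
\item For $0\le s\le t$, an arc from $(i,s)$ to $(i,s+1)$ carries $y_i(s)\ge0$.
\item For $1\le s\le t$, an arc from the center of copy $s$ to $(i,s)$ carries $y_i(s)-y_i(s-1)$, of either sign.
\end{itemize}
Trajectories are exactly the source--sink flows that equal $x(0)$ on the source arcs and are non-negative on arcs of the first kind. The objective $H:=H_{t,r-1}$ is a sum of convex functions, each of which depends on the flow on a single arc.

Let $y$ minimize $H$, let $\tilde y$ minimize $H_{t,r}$, and suppose that $\tilde y_j(t)>y_j(t)$. The difference $\tilde y-y$ is a circulation. Delete the arcs where it is zero and reverse those where it is negative. By flow conservation, every remaining arc lies on a simple directed cycle. Take such a cycle through the arc from $(j,t)$ to the sink, and let $g$ be a small positive flow around it, regarded as a signed flow in the original network. Then $g_j(t)>0$. The cycle enters the sink only once, so $g_r(t)\le0$.

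On every arc, the values of $y+g$ and $\tilde y-g$ lie between those of $y$ and $\tilde y$ and have the same sum. So both are trajectories, and convexity, applied arc by arc, gives
\[
H(y+g)+H(\tilde y-g)\le H(y)+H(\tilde y).
\]
Since $y+g$ and $y$ have different endpoints, $H(y+g)>H(y)$ by Lemma~\ref{lem:basic}(c). Hence $H(\tilde y-g)<H(\tilde y)$. Also $c_{t,r}(\tilde y_r(t)-g_r(t))\le c_{t,r}(\tilde y_r(t))$, because $c_{t,r}$ is non-increasing. Adding the last two inequalities gives $H_{t,r}(\tilde y-g)<H_{t,r}(\tilde y)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:movement}
$\E\sum_{t=1}^T\norm{z(t)-z(t-1)}_+\le(e\ln n+1)(\OPT+D)$.
\end{lemma}

\begin{proof}
Fix $t$ and $r\ge1$, and let $G:=F_{t,r}-F_{t,r-1}\ge0$. By Lemma~\ref{lem:exchange}, no coordinate other than $r$ increases from $z(t,r-1)$ to $z(t,r)$, and so coordinate $r$ does not decrease. Lemma~\ref{lem:basic}(c) then gives
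\begin{equation}\label{eq:derivative}
\norm{z(t,r)-z(t,r-1)}_+=w_r\big(z_r(t,r)-z_r(t,r-1)\big)=-\partial_rG(u).
\end{equation}
Integrate by parts in $u_r$ with the other coordinates fixed, which is valid as $G$ and $f$ are absolutely continuous in $u_r$. Since $f(0)=0$, $G\ge0$ and $f'(a)=\eta f(a)/a$,
\[
-\int_0^1(\partial_rG)\,f\,du_r=-\big[Gf\big]_{u_r=0}^{u_r=1}+\int_0^1Gf'\,du_r\le\int_0^1\frac{\eta}{u_r}\,G\,f\,du_r .
\]
With $\Lambda:=\max_i 1/u_i$, we obtain
\[
\E\norm{z(t,r)-z(t,r-1)}_+\le\eta\,\E\big[\Lambda\,(F_{t,r}-F_{t,r-1})\big].
\]
The weight $\Lambda$ depends on neither $t$ nor $r$, so the right-hand sides telescope. By the triangle inequality and Lemma~\ref{lem:basic}(a,b),
\[
\E\sum_{t=1}^T\norm{z(t)-z(t-1)}_+\le\eta\,\E\big[\Lambda\,(F_T-F_0)\big]\le\eta\,\E[\Lambda]\,(\OPT+D).
\]
Finally, $\Pr[1/u_i>a]=a^{-\eta-1}$ for $a\ge1$, so a union bound gives
\[
\E[\Lambda]\le e+\int_e^\infty n\,a^{-\eta-1}\,da=e+\frac{ne^{-\eta}}{\eta}=e+\frac1\eta.\qedhere
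\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:star}]
By Jensen's inequality, the service and movement costs of $x(t)=\E[z(t)]$ are at most the corresponding expected costs of $z(t)$. So the service cost is at most $\OPT+D$ by Lemma~\ref{lem:service}. The movement cost is at most $(2e\ln n+2)(\OPT+D)+D$ by Lemma~\ref{lem:movement} and~\eqref{eq:onesided}.
\end{proof}

\section{Beyond stars}\label{sec:general}

\subsection{Algorithm on trees}

\begin{lemma}\label{lem:tree}
Let $M$ be the leaf set of a rooted tree with $N\ge2$ edges of positive length, at most $h$ of them on any root--leaf path. Then MAP on $M$ has an algorithm with $1$-competitive service cost and $2h(e\ln N+1)$-competitive movement cost.
\end{lemma}

\begin{proof}
For a non-root vertex $v$, let $w_v$ be the length of the edge to its parent, and let $z_v$ be the sum of $z_i$ over the leaves of its subtree. Define $\norm{\cdot}$, $\norm{\cdot}_+$, $u$, $R_u$ and $\Lambda$ as before, with the index running over all $N$ non-root vertices. Then $\norm{\cdot}$ again measures movement. Let $\eta:=\ln N$, and let $D$ be the largest root--leaf distance, so that $\sum_vw_vz_v\le D$ on $\Delta$.

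Inequality~\eqref{eq:onesided} and Lemmas~\ref{lem:basic} and~\ref{lem:service} hold with the same proofs. So does Lemma~\ref{lem:exchange}, using copies of the tree in which the arc from the parent of $v$ to $v$ carries $y_v(s)-y_v(s-1)$. Thus, when a cost is added at leaf $r$, subtrees that do not contain $r$ gain no resource, and subtrees that contain $r$ lose none. The right-hand side of~\eqref{eq:derivative} becomes $-\sum_v\partial_vG$, summed over the at most $h$ non-root vertices on the path from the root to $r$. As before, $\E[-\partial_vG]\le\eta\,\E[\Lambda G]$ for each $v$, and $\eta\,\E[\Lambda]\le e\ln N+1$. The rest is unchanged.
\end{proof}

\subsection{General metrics}

We use the following theorem of Fakcharoenphol, Rao and Talwar~\cite{FRT04}. For every $n$-point metric $(M,d)$ there is a finitely supported distribution of rooted trees $\cT$ with leaf set $M$ such that $d\le d_\cT$ and $\E[d_\cT]\le O(\log n)\,d$ for every pair of points. In each tree, the edges from a vertex to its children have equal length, and lengths shrink by a factor of at least $2$ from one level to the next.

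\begin{proof}[Proof of Theorem~\ref{thm:general}]
We first reduce the depth as in~\cite{BBMN15}. Contract every edge whose lower end is an internal vertex holding more than half of its parent's leaves. The resulting tree has $h\le1+\log_2n$ and $N\le nh$. Distances between leaves shrink by a factor of at most $4$, because one of the two top edges of the connecting path survives. After scaling all trees down by a common factor, we have
\[
\E[d_\cT]\le d\qquad\text{and}\qquad d\le O(\log n)\,d_\cT .
\]
By the first inequality, the offline optimum on $\cT$ is at most $\OPT$ in expectation. Run the algorithm of Lemma~\ref{lem:tree} on $\cT$. In expectation, its service cost is $1$-competitive. By the second inequality, its movement cost under $d$ has ratio $O(\log n)\cdot O(h\log N)=O(\log^3n)$. Playing the average allocation over $\cT$ is deterministic and, by Jensen's inequality, increases neither cost.
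\end{proof}

\section{Conclusion}\label{sec:conclusion}

Our algorithm keeps the whole history and evaluates an expectation, whereas the algorithm of~\cite{BC21} stores only $2n$ numbers. Against an oblivious adversary the expectation can be avoided: by Lemmas~\ref{lem:service} and~\ref{lem:movement}, it suffices to sample $u$ once and follow the leader, solving one convex flow problem per step. Can $1$-competitive service cost and $O(\log n)$-competitive movement cost be achieved with a state of $O(n)$ numbers?

On general metrics, a gap remains between Theorem~\ref{thm:general} and the $\Omega(\log^2n)$ lower bound that MAP inherits from MTS~\cite{BCR23}. It would be interesting to know whether a better distribution of prices closes it.

\begin{thebibliography}{BKLLS20}

\bibitem[AGGT21]{AGGT21}
C.~J. Argue, A.~Gupta, G.~Guruganesh, and Z.~Tang.
Chasing convex bodies with linear competitive ratio.
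\emph{J. ACM}, 68(5), 2021.

\bibitem[ALST14]{ALST14}
J.~Abernethy, C.~Lee, A.~Sinha, and A.~Tewari.
Online linear optimization via smoothing.
In \emph{COLT}, 2014.

\bibitem[BBMN15]{BBMN15}
N.~Bansal, N.~Buchbinder, A.~Madry, and J.~Naor.
A polylogarithmic-competitive algorithm for the $k$-server problem.
\emph{J. ACM}, 62(5), 2015.

\bibitem[BC21]{BC21}
N.~Bansal and C.~Coester.
Online metric allocation.
arXiv:2111.15169, 2021. Conference version: Online metric allocation and time-varying regularization, \emph{ESA}, 2022. Theorem numbers refer to the arXiv version.

\bibitem[BCLL19]{BCLL19}
S.~Bubeck, M.~B. Cohen, J.~R. Lee, and Y.~T. Lee.
Metrical task systems on trees via mirror descent and unfair gluing.
In \emph{SODA}, 2019.

\bibitem[BCR23]{BCR23}
S.~Bubeck, C.~Coester, and Y.~Rabani.
The randomized $k$-server conjecture is false!
In \emph{STOC}, 2023.

\bibitem[BKLLS20]{BKLLS20}
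S.~Bubeck, B.~Klartag, Y.~T. Lee, Y.~Li, and M.~Sellke.
Chasing nested convex bodies nearly optimally.
In \emph{SODA}, 2020.

\bibitem[BLS92]{BLS92}
A.~Borodin, N.~Linial, and M.~E. Saks.
An optimal on-line algorithm for metrical task system.
\emph{J. ACM}, 39(4), 1992.

\bibitem[FRT04]{FRT04}
J.~Fakcharoenphol, S.~Rao, and K.~Talwar.
A tight bound on approximating arbitrary metrics by tree metrics.
\emph{J. Comput. Syst. Sci.}, 69(3), 2004.

\bibitem[GP81]{GP81}
D.~Gale and T.~Politof.
Substitutes and complements in network flow problems.
\emph{Discrete Appl. Math.}, 3(3), 1981.

\bibitem[GV85]{GV85}
F.~Granot and A.~F. Veinott, Jr.
Substitutes, complements and ripples in network flows.
\emph{Math. Oper. Res.}, 10(3), 1985.

\bibitem[KMPS26]{KMPS26}
T.~Kesselheim, M.~Molinaro, K.~Patton, and S.~Singla.
Online algorithms via minimax and posterior matching.
arXiv:2608.01616, 2026.

\bibitem[KP95]{KP95}
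E.~Koutsoupias and C.~H. Papadimitriou.
On the $k$-server conjecture.
\emph{J. ACM}, 42(5), 1995.

\bibitem[KV05]{KV05}
A.~Kalai and S.~Vempala.
Efficient algorithms for online decision problems.
\emph{J. Comput. Syst. Sci.}, 71(3), 2005.

\bibitem[Ope26]{OAI26}
OpenAI.
Squared-logarithmic randomized $k$-server on arbitrary metrics.
Preprint, \url{https://github.com/openai/math}, September 2026.

\bibitem[Sel20]{Sel20}
M.~Sellke.
Chasing convex bodies optimally.
In \emph{SODA}, 2020. arXiv:1905.11968.

\end{thebibliography}

\end{document}
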